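\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\pic}{Pic}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Ternary quartic forms and Manin's conjecture]
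{On the divisor problem for ternary quartic forms, and Manin's
conjecture for a family of Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An asymptotic formula is obtained for the sum of the divisor function
over the values of any non-singular ternary quartic form. The
conjecture of Manin and Peyre is deduced for the split Fano threefolds
over $\Q$ in family 3-9 of Mori and Mukai. The argument uses the
Riemann hypothesis for Dedekind zeta functions, proofs of which have
recently been announced.
\end{abstract}

\maketitle

\section{Introduction}

Let $F\in\Z[x_1,x_2,x_3]$ be a non-singular quartic form, and let
$\cC\subset\PP^2$ be the curve of genus three that it defines. Write
$|\x|=\max_i|x_i|$, and let $\tau$ be the divisor function. We are
concerned with the behaviour, as $X\to\infty$, of
$$
D(X)=\sum_{\substack{\x\in\Z^3,\ |\x|\leq X\\ F(\x)\neq0}}\tau(|F(\x)|),
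$$
and with a case of Manin's conjecture that depends on sums of this
kind.

Divisor sums over the values of a polynomial have been evaluated by
Hooley \cite{hoo63} for quadratic polynomials in one variable, by
Greaves \cite{greaves} for irreducible binary cubic forms, and by
Daniel \cite{daniel} for irreducible binary quartic forms. Reducible
binary quartics were taken up by de la Bret\`eche and Browning
\cite{bb}, and Leung and Pandey \cite{lp} have recently saved a power
in the error term for $x_1^4+x_2^4$. Blomer \cite{blomer} has treated
higher divisor functions on incomplete norm forms. His work includes
ternary quartics, but these are products of four conjugate linear
forms. For non-singular $F$ the order of magnitude of $D(X)$ is
accessible by general methods, such as those of Chan, Koymans, Pagano
and Sofos \cite{ckps}. We know of no such $F$ for which an asymptotic
formula has been found, even conditionally.

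The difficulty is that one has to count solutions of
$F(\x)\equiv0\pmod q$ with $|\x|\leq X$, for moduli $q$ almost as large
as $X^2$. For a binary form the solutions lie on lattices of
determinant $q$, which are just fine enough. For a ternary form they
lie on about $q$ lattices of determinant $q^2$, and counting points on
each lattice takes one no further than $q=X^{3/2}$. We will bridge the
gap by finding cancellation between different moduli. Its source is
the following statement, which we need when $K$ is $\Q$ or a quartic
field.

\medskip
\noindent{\bf (ERH)}\ \emph{For any number field $K$, the Dedekind zeta
function $\zeta_K(s)$ has no zero with $\Re(s)>1/2$.}
\medskip

This is Theorem 1.1 of a preprint of Liu \cite{liu}, whose introduction
also describes the proof by OpenAI and related work of Scott. These
preprints are very recent and we have not checked them, so we display
the dependence in our theorems. Granted \cite[Theorem 1.1]{liu}, both
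theorems are unconditional. Lemma \ref{cancel} is the only place where
(ERH) is invoked. Let $\vr(q)$ be the number of $\x\in(\Z/q\Z)^3$ with
$F(\x)\equiv0\pmod q$.

\begin{thm}\label{t1}
Assume {\rm(ERH)}. Then for any non-singular quartic form
$F\in\Z[x_1,x_2,x_3]$ we have $D(X)\sim c_FX^3\log X$ as
$X\to\infty$, where
$$
c_F=32\prod_p\Big(1-\frac1p\Big)\sum_{k\geq0}\frac{\vr(p^k)}{p^{3k}}>0.
$$
\end{thm}

In particular this applies to $x_1^4+x_2^4+x_3^4$. The proof also shows
how the divisors are distributed in size, and this information allows
us to count rational points on a threefold attached to $F$.

Let $P=\PP(\mathcal{O}\oplus\mathcal{O}(2))$ be the $\PP^1$-bundle over
$\PP^2$ whose points are triples $(\x;y,r)$ with $\x\neq\mathbf{0}$ and
$(y,r)\neq(0,0)$, subject to the identification
$(\x;y,r)=(a\x;a^2by,br)$ for non-zero $a,b$. Let $V$ be the blow-up of
$P$ along the curve $y=F(\x)=0$. On putting $(y,F(\x))=u(s,v)$, we may
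represent the points of $V$ by the solutions $(\x,u,v,r,s)$ of
\begin{equation}\label{torsor}
uv=F(\x),\qquad \x\neq\mathbf{0},\quad (r,su)\neq(0,0),\quad
(s,v)\neq(0,0),
\end{equation}
modulo an action of $\mathbb{G}_m^3$. The varieties $V$ make up family
3-9 in the classification of smooth Fano threefolds by Mori and Mukai
\cite{mm}. They have Picard number $3$ and anticanonical degree $26$,
and depend on six moduli. Every member of the family over $\Q$ that is
split, in the sense that Galois acts trivially on its Picard group,
arises in this way. Indeed the contractions are then defined over $\Q$,
and a Severi--Brauer surface that contains a quartic curve is $\PP^2$.

The sixteen monomials
\begin{equation}\label{sections}
x_ix_jx_krs,\qquad x_is^2u,\qquad x_ir^2v
\end{equation}
are anticanonical sections with no common zero. Let $H$ be the
pull-back to $V(\Q)$ of the standard height on $\PP^{15}(\Q)$ under the
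morphism that they define. The planes $r=0$ and $s=0$ each contain
$\gg B^3$ points of height at most $B$, so we work on the open subset
$U\subset V$ on which $rsuv\neq0$, and put
$$
N_{U,H}(B)=\#\{x\in U(\Q):H(x)\leq B\}.
$$
Manin's conjecture \cite{fmt} asserts that
$N_{U,H}(B)\sim c_{V,H}B(\log B)^2$, and a value for $c_{V,H}$ has been
predicted by Peyre \cite{peyre}.

\begin{thm}\label{t2}
Assume {\rm(ERH)}. Then for any non-singular quartic form
$F\in\Z[x_1,x_2,x_3]$ we have
$$
N_{U,H}(B)\sim\Big(\frac{\omega_\infty}{15}
\prod_p\Big(1-\frac1p\Big)^3\omega_p\Big)B(\log B)^2
$$
as $B\to\infty$, where $\omega_\infty$ and $\omega_p$ are given in Lemma
\ref{densities}.
\end{thm}

We check in \S\ref{agree} that this is Peyre's constant. Neither theorem
comes with an explicit error term, and the non-split members of the
family are not treated.

Both results rest on Lemma \ref{level}, which counts the solutions of
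$q\mid F(\x)$ on average over $q\leq X^{2-\delta}$. In \S\ref{attack}
we apply Poisson summation in $\x$. Each non-zero frequency defines a
line in $\PP^2$, which usually meets $\cC$ in a point defined over a
quartic field $K$. Since $F$ is homogeneous, the exponential sums that
arise are essentially the coefficients of $\zeta_K(s)/\zeta(s)$.
Square-root cancellation in their sum over $q$ is exactly what is needed
to pass from $X^{3/2}$ to $X^{2-\delta}$. The idea of summing over the
modulus by means of the $L$-functions of hyperplane sections is due to
Hooley \cite{hoo86}, and was developed by Heath-Brown \cite{hb}, in
conditional work on cubic forms. Quotients $\zeta_K/\zeta$ for varying
cubic fields play a related part in \cite{lp}. The moduli close to $X^2$
remain out of reach, but we show in \S\ref{prelim} that they can be
discarded, by adapting two arguments of Erd\H{o}s \cite{e45,e52}.

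Most of the known cases of Manin's conjecture for Fano threefolds come
from a group acting with a dense orbit. These include flag varieties
\cite{fmt}, toric varieties \cite{bt}, equivariant compactifications of
$\mathbb{G}_a^3$ \cite{clt}, and the spherical threefolds of Blomer,
Br\"udern, Derenthal and Gagliardi \cite{bbdg}. None of these results
applies to $V$, since a connected group of automorphisms preserves
$\cC$ and so acts trivially on the base $\PP^2$. Closer in spirit is the
work of Bonolis, Browning and Huang \cite{bbh} on certain hypersurfaces
of bidegree $(1,2)$ in $\PP^1\times\PP^3$. For $V$ itself, the earlier
results known to us are the general lower bounds of Manin \cite{manin}
and the upper bounds for Fano conic bundles of Tanimoto \cite{tan}.

\section{Agreement with Peyre's constant}\label{agree}

The predicted constant is $c_{V,H}=\alpha(V)\beta(V)\tau_H(V)$, and we
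compute its three factors in turn. The action of $\mathbb{G}_m^3$ on
\eqref{torsor} is
$$
(a,b,c)\cdot(\x,u,v,r,s)=(a\x,\,cu,\,a^4c^{-1}v,\,br,\,a^2bc^{-1}s).
$$
Over both $\Q$ and $\overline{\Q}$, the group $\pic V$ is free on the
classes $L,E,G$ of the divisors $x_1=0$, $u=0$ and $r=0$. Hence
$\beta(V)=1$. The divisors $v=0$ and $s=0$ have classes $4L-E$ and
$2L+G-E$. Since $-K_P=5L+2G$, we have
$$
-K_V=5L+2G-E,
$$
which is the class of each monomial in \eqref{sections}.

The affine variety $uv=F(\x)$ in $\mathbb{A}^7$ is normal, and the
conditions in \eqref{torsor} remove a subset of codimension at least
two. Every effective divisor on $V$ is therefore cut out by a
polynomial in the coordinates, and the effective cone is spanned by
$E$, $4L-E$, $G$ and $2L+G-E$. Let a linear form take the values
$a,b,\gamma$ on $L,E,G$. It takes the value $1$ on $-K_V$ when
$2\gamma=1-5a+b$. It then lies in the dual cone precisely when $(a,b)$
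belongs to
\begin{equation}\label{polygon}
\cP=\{(a,b)\in\R^2:\ 0\leq b\leq4a,\ \ 5a-1\leq b\leq1-a\}.
\end{equation}
This quadrilateral has vertices $(0,0)$, $(\frac15,0)$,
$(\frac13,\frac23)$, $(\frac15,\frac45)$ and area $2/15$. Thus
$$
\alpha(V)=\tfrac12\meas(\cP)=\tfrac1{15}.
$$

To describe the Tamagawa number, put $f(\x)=|F(\x)|/|\x|^4$ and
$$
\phi(t)=\begin{cases}1+\frac12\log(1/t)&\text{if }0<t\leq1,\\
t^{-1/2}&\text{if }t\geq1.\end{cases}
$$
Let $\nu_p$ be the $p$-adic valuation and let
$\cZ_p=\Z_p^3\setminus p\Z_p^3$. Haar measure is normalised so that
$\Z_p$ has mass $1$.

\begin{lem}\label{densities}
We have $\tau_H(V)=\omega_\infty\prod_p(1-1/p)^3\omega_p$, where
\begin{align*}
\omega_\infty&=6\int_{|\x|\leq1}\phi(f(\x))\dd\x,\\
\omega_p&=\Big(1-\frac1p\Big)^{-1}\int_{\cZ_p}
\Big(1+\frac1p+\Big(1-\frac1p\Big)\nu_p(F(\x))\Big)\dd\x.
\end{align*}
\end{lem}

\begin{proof}
The $L$-function of $\pic V$ is $\zeta(s)^3$, which accounts for the
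convergence factors. We use the chart $x_3=r=u=1$, in which $s=y$ and
$v=F(\x)$. The inverse of the form
$\mathrm{d}x_1\wedge\mathrm{d}x_2\wedge\mathrm{d}y$ is the rational
anticanonical section $x_3^5r^2/u$, which equals $1$ in this chart. At
any place, with $\x=(x_1,x_2,1)$ and with the absolute value of that
place, the local density is therefore
$$
\int\frac{\mathrm{d}x_1\dd x_2\dd y}
{|\x|\max\{|\x|^2|y|,|y|^2,|F(\x)|\}}
=\int\frac{I(\x)}{|\x|^3}\dd x_1\dd x_2,
$$
where
$$
I(\x)=\int\frac{\mathrm{d}y}{\max\{|y|,|y|^2,|F(\x)|/|\x|^4\}}.
$$
The function $I$ is invariant under scaling. Hence the density equals
$\frac32\int_{|\x|\leq1}I(\x)\dd\x$ at the real place, and
$(1-1/p)^{-1}\int_{\cZ_p}I(\x)\dd\x$ at $p$. Over $\R$ we find that
$I(\x)=4\phi(f(\x))$. For $\x\in\cZ_p$ with $\nu_p(F(\x))=\nu$, the
ranges $|y|>1$, $p^{-\nu}<|y|\leq1$ and $|y|\leq p^{-\nu}$ contribute
$1/p$, $\nu(1-1/p)$ and $1$ to $I(\x)$. The lemma follows.
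\end{proof}

The constant in Theorem \ref{t2} is thus equal to $c_{V,H}$.

\section{Opening manoeuvres}\label{prelim}

This section contains the upper bounds that we need, all of which are
unconditional. Let $\cZ$ be the set of primitive $\x\in\Z^3$ with
$F(\x)\neq0$. We write $\gcd(\x)$ for the greatest common divisor of
the components of $\x$, and $\gcd(\x,q)$ for $\gcd(\gcd(\x),q)$.
Implied constants may depend on $F$, and on a small number $\ve>0$ that
need not be the same at each occurrence.

By the Nullstellensatz there is a positive integer $\Delta$ such that
the ideal of $\Z[\x]$ generated by the partial derivatives of $F$
contains $\Delta x_i^N$ for $i=1,2,3$ and some $N$. Thus for
$\x\in\cZ_p$, some component of $\nabla F(\x)$ has valuation at most
$\nu_p(\Delta)$. For $p\nmid\Delta$ the reduction of $\cC$ is a smooth
quartic, and $\#\cC(\F_p)=p+O(p^{1/2})$ by Weil's theorem. Define the
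multiplicative functions
\begin{align*}
\vr^*(q)&=\#\{\ba\in(\Z/q\Z)^3:\gcd(\ba,q)=1,\ q\mid F(\ba)\},\\
g(q)&=\frac{\vr^*(q)}{q^3}\prod_{p\mid q}\Big(1-\frac1{p^3}\Big)^{-1}.
\end{align*}
Hensel's lemma gives $\vr^*(p^k)\ll p^{2k}$ for every prime power, so
that
\begin{equation}\label{g}
g(p)=p^{-1}+O(p^{-3/2}),\qquad g(p^k)\ll p^{-k},\qquad
g(q)\ll q^{-1+\ve}.
\end{equation}
Our first estimate will dispose of moduli with a large square factor.

\begin{lem}\label{squares}
Let $1\leq d\leq X$. Then
$$
\#\{\x\in\cZ:|\x|\leq X,\ d^2\mid F(\x)\}\ll d^\ve(X^3d^{-2}+X^2).
$$
\end{lem}

\begin{proof}
Write $\x=\ba+d\bz$, where $\ba\in[0,d)^3$ represents one of the
$\vr^*(d)\ll d^{2+\ve}$ relevant classes modulo $d$, and $|\bz|\ll X/d$.
Then $F(\ba)/d+\nabla F(\ba)\cdot\bz\equiv0\pmod d$. Since
$\gcd(\nabla F(\ba),d)$ divides $\Delta$, this confines $\bz$ to a coset
of a sublattice of $\Z^3$ of index $\gg d$. The successive minima of
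this lattice are at least $1$, so there are
$O((X/d)^2+(X/d)^3/d)$ choices for $\bz$.
\end{proof}

Let $\tau_z(n)$ be the number of divisors of $n$ that have no prime
factor greater than $z$. The next proof follows the method of Erd\H{o}s
\cite{e52}.

\begin{lem}\label{upper}
Let $X\geq2$ and $\lambda\geq1/X$, and let $\mathcal{R}$ be the set of
$\x\in\cZ$ with $|\x|\leq X$ and $|F(\x)|\leq\lambda X^4$. Then
$$
\sum_{\x\in\mathcal{R}}\tau(|F(\x)|)\ll\lambda^{1/4}X^3\log X,
$$
and for $2\leq z\leq X^{1/4}$ we have
$$
\sum_{\x\in\mathcal{R}}\tau_z(|F(\x)|)\ll\lambda^{1/4}X^3\log z.
$$
\end{lem}

When $\lambda$ is a sufficiently large constant, $\mathcal{R}$ contains
every $\x\in\cZ$ with $|\x|\leq X$.

\begin{proof}
We may suppose that $X$ is large, so that $|F(\x)|\leq X^5$ on
$\mathcal{R}$. For $z=X^{1/4}$ and $n\leq X^5$ we have
$\tau(n)\leq2^{20}\tau_z(n)$, and so only the second bound needs proof.

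After a fixed unimodular change of variables we have $F(1,0,0)\neq0$.
For given $x_2,x_3$, the condition $|F(\x)|\leq\lambda X^4$ then places
$x_1$ within $O(\lambda^{1/4}X)$ of one of four complex roots. Since
$\lambda^{1/4}X\geq X^{3/4}$, a division into residue classes yields
\begin{equation}\label{small}
\#\{\x\in\mathcal{R}:a\mid F(\x)\}\ll\lambda^{1/4}X^3g(a)
\qquad(a\leq X^{1/2}).
\end{equation}
Let $P^+(a)$ be the greatest prime factor of $a$. For $y\geq2$ and
$0\leq\beta\leq\min\{1/4,28/\log y\}$, it follows from \eqref{g} that
\begin{equation}\label{rankin}
\sum_{P^+(a)\leq y}g(a)a^\beta
\ll\exp\Big(\sum_{p\leq y}p^{\beta-1}\Big)\ll\log y.
\end{equation}

We have to count pairs $(\x,q)$ with $q\mid F(\x)$ and $P^+(q)\leq z$.
Those with $q\leq X^{1/4}$ are dealt with by \eqref{small} and the case
$\beta=0$ of \eqref{rankin}. If $q>X^{1/4}$ we multiply its prime
factors in increasing order, with multiplicity, until the product $a$
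first exceeds $X^{1/4}$. Then $q=ab$, where $X^{1/4}<a\leq X^{1/2}$ and
no prime factor of $b$ is less than $P^+(a)$.

If $P^+(a)\leq e^{112}$, the number of possible $b$ for given $\x$ and
$a$ is $O(X^\ve)=O(a^{1/4})$. By \eqref{small} and \eqref{rankin} these
pairs contribute $O(\lambda^{1/4}X^3)$. Otherwise
$y^{1/2}<P^+(a)\leq y$, where $y=z^{2^{-j}}>e^{112}$ for some $j\geq0$.
Now $F(\x)$ has at most $10\log X/\log y$ prime factors exceeding
$y^{1/2}$, counted with multiplicity. Since $2^{10}<e^7$, the number of
possible $b$ is at most $X^{7/\log y}\leq a^\beta$, where
$\beta=28/\log y$. These pairs therefore contribute
$O(\lambda^{1/4}X^32^{-j}\log z)$, and it remains to sum over $j$.
\end{proof}

We can now show that a short range of divisors, on the logarithmic
scale, carries little weight. The use of Sperner's theorem for such a
purpose goes back to Erd\H{o}s \cite{e45}.

\begin{lem}\label{window}
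For any $\eta>0$ there exists $\delta>0$ such that, for all large $X$
and uniformly in $Y>0$, we have
$$
\sum_{\x\in\cZ,\ |\x|\leq X}\#\{u\in[Y,YX^\delta]:u\mid F(\x)\}
\leq\eta X^3\log X.
$$
\end{lem}

\begin{proof}
Let $M,n\in\N$. We claim that a set of divisors of $n$, none of which
divides another, has at most $\tau(n)/M+M^{M^2}$ elements. If
$p^M\mid n$ for some $p$, then the divisors fall into chains of length
greater than $M$, and the claim follows. Suppose next that $n$ has
$k\geq M^2$ distinct prime factors. Choosing two distinct exponents in
$\{0,\dots,\nu_p(n)\}$ for each $p\mid n$ selects a Boolean lattice of
$2^k$ divisors. By Sperner's theorem our set contains a proportion at
most $2^{-k}\binom{k}{[k/2]}\leq k^{-1/2}$ of these. Every divisor lies
in the same number of such lattices, so the claim follows on averaging.
In the remaining case $\tau(n)\leq M^{M^2}$.

Take $z=X^\delta$ with $\delta\leq1/4$, and write $|F(\x)|=n_1n_2$,
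where the prime factors of $n_1$ are at most $z$ and those of $n_2$
exceed $z$. Fix $a\mid n_1$. Among the divisors $b$ of $n_2$ with
$ab\in[Y,Yz]$, none divides another. The summand in the lemma is
therefore at most
$$
M^{-1}\tau(|F(\x)|)+M^{M^2}\tau_z(|F(\x)|).
$$
By Lemma \ref{upper} the sum is
$O((M^{-1}+M^{M^2}\delta)X^3\log X)$. We choose $M$ large and then
$\delta$ small.
\end{proof}

\section{The main attack}\label{attack}

Let $w$ and $W$ be fixed smooth functions of compact support on $\R^3$
and $(0,\infty)$ respectively. The object of this section is to
estimate
$$
A_m(X,Q)=\sum_{q\equiv0\,(\mathrm{mod}\ m)}W\Big(\frac qQ\Big)
\sum_{\substack{\x\in\cZ\\ q\mid F(\x)}}w\Big(\frac{\x}X\Big),
$$
for small $m\in\N$ and for $Q$ almost as large as $X^2$. Poisson
summation will lead us to the sums
$$
S_q(\bc)=\sum_{\substack{\ba\,(\mathrm{mod}\ q)\\
\gcd(\ba,q)=1,\ q\mid F(\ba)}}e^{2\pi i\ba\cdot\bc/q}
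\qquad(\bc\in\Z^3).
$$
We study their average over $q$ in \S\ref{lines}, and return to
$A_m(X,Q)$ in \S\ref{poisson}.

\subsection{Line sections and exponential sums}\label{lines}

Call a non-zero vector $\bc\in\Z^3$ \emph{general} if the restriction of
$F$ to the plane $\bc\cdot\x=0$ is a binary form that is irreducible
over $\Q$, and \emph{special} otherwise. We use two theorems of
Faltings. By \cite{f83} the set $\cC(\Q)$ is finite. By \cite{f94}, a
geometrically irreducible closed subvariety of an abelian variety over
$\Q$, in which the rational points are Zariski dense, is a translate of
an abelian subvariety.

\begin{lem}\label{special}
For any $T>0$ there are $O(T^2)$ special vectors with $|\bc|\leq T$.
\end{lem}

\begin{proof}
It is enough to show that the special vectors are zeros of a fixed
non-zero form. If $\bc$ is special, then the line $\bc\cdot\x=0$ passes
through a rational point of $\cC$, or through a pair of conjugate
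quadratic points. In the first case $\bc$ lies on one of finitely many
planes.

In the second case the pair is a rational point of the symmetric square
$\cC^{(2)}$. Map $\cC^{(2)}$ to the Jacobian $J$ of $\cC$ by sending a
divisor $\mathfrak{d}$ to the class of $2\mathfrak{d}-K_{\cC}$. The
image has dimension at most $2$, and the differences of its points
generate $J$, which has dimension $3$. So the image is not a translate
of an abelian subvariety, and its rational points are not Zariski
dense. It follows that $\cC^{(2)}(\Q)$ lies in a closed subset of
dimension at most $1$. The same is then true of its image under the
morphism from $\cC^{(2)}$ to the dual plane that sends $\mathfrak{d}$ to
the line it spans.
\end{proof}

Since $F$ is homogeneous, we have $S_q(k\bc)=S_q(\bc)$ whenever
$\gcd(k,q)=1$. The Chinese remainder theorem therefore shows that
$S_q(\bc)$ is multiplicative in $q$. Let $n_{\bc}(p)$ be the number of
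points of $\cC(\F_p)$ at which $\bc\cdot\x$ vanishes. Summing first over
the non-zero multiples of each point, we obtain
$S_p(\bc)=pn_{\bc}(p)-\#\cC(\F_p)$. A smooth quartic contains no line,
so that $n_{\bc}(p)\leq4$ and
\begin{equation}\label{Sp}
p^{-1}S_p(\bc)=n_{\bc}(p)-1+O(p^{-1/2})
\end{equation}
when $p\nmid\Delta\gcd(\bc)$. For all primes we have
\begin{equation}\label{Sp'}
p^{-1}S_p(\bc)\ll\gcd(\bc,p).
\end{equation}

\begin{lem}\label{cancel}
Let $\Psi$ be a smooth function, supported in a fixed compact subset of
$(0,\infty)$, with $\Psi,\Psi',\Psi''\ll1$. For $\bc\neq\mathbf{0}$,
$n\in\N$ and $Y>0$, put
$$
\Sigma=\sum_{\gcd(q,n)=1}\mu^2(q)\frac{S_q(\bc)}q\Psi\Big(\frac qY\Big).
$$
Then $\Sigma\ll|\bc|^\ve Y^{1+\ve}$. If $\bc$ is general and
{\rm(ERH)} holds, then
$$
\Sigma\ll(n|\bc|)^\ve\gcd(\bc)^{1/2}Y^{1/2+\ve}.
$$
\end{lem}

\begin{proof}
By \eqref{Sp'} we have $\Sigma\ll\sum_{q\ll Y}q^\ve\gcd(\bc,q)$, which
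gives the first bound.

Let $\bc$ be general. The lattice of integer vectors orthogonal to $\bc$
has a basis $\ba,\bb$ with $|\ba|,|\bb|\ll|\bc|$, and $F(t\ba+\bb)$ is an
irreducible quartic polynomial in $t$. Let $K$ be the field generated by
one of its roots, and let $d$ be the product of its leading coefficient
and its discriminant. Both $d$ and the discriminant $d_K$ of $K$ are
$O(|\bc|^A)$ for an absolute constant $A$. For
$p\nmid d\Delta\gcd(\bc)$, the number $n_{\bc}(p)$ counts the roots of
this polynomial modulo $p$. It is therefore the number of prime ideals
of norm $p$ in $K$.

For $s=\sigma+it$ with $\sigma>1$, define the Euler product $\Pi(s)$ by
$$
\sum_{\gcd(q,n)=1}\frac{\mu^2(q)S_q(\bc)}{q^{1+s}}
=\prod_{p\nmid n}\Big(1+\frac{S_p(\bc)}{p^{1+s}}\Big)
=\frac{\zeta_K(s)}{\zeta(s)}\Pi(s).
$$
Each factor of $\Pi(s)$ is holomorphic for $\sigma>0$. Suppose that
$\sigma\geq1/2$. By \eqref{Sp} the factor at $p$ is
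$1+O(p^{-1/2-\sigma})$ when $p\nmid nd\Delta\gcd(\bc)$, and by
\eqref{Sp'} it is $O(\gcd(\bc,p)^{1/2})$ for every $p$. Hence $\Pi(s)$ is
holomorphic for $\sigma>1/2$, with
$$
\Pi(s)\ll(n|\bc|)^\ve\gcd(\bc)^{1/2}\qquad(\sigma\geq1/2+\ve).
$$
Under (ERH) the quotient $\zeta_K(s)/\zeta(s)$ is also holomorphic for
$\sigma>1/2$, since the poles at $s=1$ cancel. Littlewood's bound for
the logarithm of an $L$-function \cite[Theorem 5.19]{ik}, applied to
both $\zeta_K$ and $\zeta$, gives
$$
\zeta_K(s)/\zeta(s)\ll(|d_K|(2+|t|))^\ve\qquad(\sigma\geq1/2+\ve),
$$
uniformly for quartic fields $K$. The Mellin transform of $\Psi$ is
$O(|s|^{-2})$ for $1/2\leq\sigma\leq2$. We express $\Sigma$ by Mellin
inversion and move the line of integration to $\sigma=1/2+\ve$, to
obtain the second bound.
\end{proof}

\subsection{Summation over $\x$ and $q$}\label{poisson}

Assume (ERH), and fix $\delta\in(0,1)$. Implied constants may now depend
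on $\delta$, $w$ and $W$. Let $X$ be large, and suppose that
$$
X^\delta\leq Q\leq X^{2-\delta},\qquad m\leq Z=X^{\delta/16}.
$$
We call an error \emph{acceptable} if it is $O(X^{3+\ve}/Z)$.

Write each multiple $q$ of $m$ as $q_1q_2$, where $q_1$ is the product of
the primes $p\nmid m$ with $\nu_p(q)=1$. Then $q_2$ runs over a certain
set of multiples of $m$, and for each $q_2$ the number $q_1$ runs over
all square-free integers coprime to $q_2$. If $d^2$ is the largest
square dividing $q$, then $q_2\leq md^3$. Thus $q_2>Z^4$ implies that
$d>Z$. By Lemma \ref{squares} and the bound $\tau(|F(\x)|)\ll X^\ve$,
such $q$ contribute
$$
\ll X^\ve\sum_{Z<d\ll Q^{1/2}}\Big(\frac{X^3}{d^2}+X^2\Big)
\ll X^\ve\Big(\frac{X^3}Z+X^2Q^{1/2}\Big)
$$
to $A_m(X,Q)$, which is acceptable. Let $\mathcal{Q}$ be the set of
multiples of $m$ with $q_2\leq Z^4$.

There are $O(1)$ primitive zeros of $F$, and we may include them in the
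sum over $\x$ at a cost of $O(Q)$. For $q>1$ put
$$
N_q(Y)=\sum_{\substack{\x\in\Z^3,\ \gcd(\x,q)=1\\ q\mid F(\x)}}
w\Big(\frac{\x}Y\Big).
$$
By M\"obius inversion, the sum over all primitive $\x$ with
$q\mid F(\x)$ is equal to $\sum_{\gcd(k,q)=1}\mu(k)N_q(X/k)$, and only
$k\ll X$ can contribute. On separating the zeros of $F$, we see that the
terms with $k>Z$, summed over $q$, give
$$
\ll\sum_{Z<k\ll X}\Big(\frac{X^{3+\ve}}{k^3}+\frac{XQ}k\Big),
$$
which is again acceptable. For the other terms we use Poisson summation,
in the form
$$
N_q(Y)=\frac{Y^3}{q^3}\sum_{\bc\in\Z^3}S_q(\bc)\,
\widehat w\Big(\frac{Y\bc}q\Big).
$$
Up to an acceptable error, $A_m(X,Q)$ is therefore
\begin{equation}\label{dual}
X^3\sum_{k\leq Z}\frac{\mu(k)}{k^3}\sum_{\bc\in\Z^3}
\sum_{\substack{q\in\mathcal{Q}\\ \gcd(q,k)=1}}
\frac{S_q(\bc)}{q^3}W\Big(\frac qQ\Big)
\widehat w\Big(\frac{X\bc}{kq}\Big).
\end{equation}

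We deal first with the non-zero frequencies. Let $T=ZQX^{\ve-1}$. The
rapid decay of $\widehat w$ shows that the terms with $|\bc|>T$
contribute $O(1)$. For fixed $k$, $\bc$ and $q_2$, the sum over $q_1$ in
\eqref{dual} equals
$$
\frac1{Q^2}\cdot\frac{S_{q_2}(\bc)}{q_2}
\sum_{\gcd(q_1,kq_2)=1}\mu^2(q_1)\frac{S_{q_1}(\bc)}{q_1}
\Psi\Big(\frac{q_1}{Q/q_2}\Big),
$$
where
$$
\Psi(t)=\frac{W(t)}{t^2}\,\widehat w\Big(\frac{X\bc}{kQt}\Big).
$$
Since $\widehat w$ is a Schwartz function, the derivatives of $\Psi$ are
bounded uniformly in $X\bc/(kQ)$. We apply Lemma \ref{cancel}, using its
first bound for the $O(T^2)$ special vectors of Lemma \ref{special} and
its second for the general ones. We also have
$$
\sum_{q_2\leq Z^4}\frac{|S_{q_2}(\bc)|}{q_2}\leq Z^{12},\qquad
\sum_{0<|\bc|\leq T}\gcd(\bc)^{1/2}\ll T^3.
$$
The terms with $0<|\bc|\leq T$ therefore contribute
$$
\ll\frac{X^{3+\ve}Z^{12}}{Q^2}\big(T^3Q^{1/2}+T^2Q\big)
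\ll X^\ve Z^{15}\big(Q^{3/2}+XQ\big)\ll X^{3-\delta+\ve}Z^{15}.
$$
This is acceptable, by our choice of $Z$.

There remains $\bc=\mathbf{0}$, for which $S_q(\mathbf{0})=\vr^*(q)$.
There are $O(Q/Z)$ multiples $q\ll Q$ of $m$ outside $\mathcal{Q}$. In
view of \eqref{g}, we may thus remove the conditions $k\leq Z$ and
$q_2\leq Z^4$ with an acceptable error. On summing over $k$ we are left
with
$$
\frac{X^3\widehat w(\mathbf{0})}{\zeta(3)}
\sum_{q\equiv0\,(\mathrm{mod}\ m)}g(q)W\Big(\frac qQ\Big).
$$
Now $\sum_{m\mid q}g(q)q^{-s}=\zeta(1+s)G_m(s)$, where
$$
G_m(s)=\prod_p\Big(1-\frac1{p^{1+s}}\Big)
\sum_{k\geq\nu_p(m)}\frac{g(p^k)}{p^{ks}}.
$$
For $\Re(s)\geq-1/4$, it follows from \eqref{g} that the factor at $p$
is $1+O(p^{-5/4})$ if $p\nmid m$, and $O(p^{-3\nu_p(m)/4})$ if $p\mid m$.
Hence $G_m(s)$ is holomorphic and bounded there, uniformly in $m$. By
Mellin inversion the sum over $q$ is
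$G_m(0)\int_0^\infty W(t)t^{-1}\dd t+O(Q^{-1/4})$. Put
\begin{equation}\label{kappa}
\kappa(m)=\frac{G_m(0)}{\zeta(3)}=\prod_p\Big(1-\frac1p\Big)
\sum_{k\geq\nu_p(m)}\meas\{\x\in\cZ_p:p^k\mid F(\x)\},
\end{equation}
and note that $\kappa(m)\ll m^{-1+\ve}$. Our conclusion may be recorded
as follows.

\begin{lem}\label{level}
Assume {\rm(ERH)} and let $\delta\in(0,1)$. Then, uniformly for
$X^\delta\leq Q\leq X^{2-\delta}$ and $m\leq X^{\delta/16}$, we have
$$
A_m(X,Q)=\kappa(m)X^3\int_{\R^3}w(\x)\dd\x
\int_0^\infty W(t)\frac{\mathrm{d}t}t+O(X^{3-\delta/20}).
$$
\end{lem}

\section{The divisor sum}\label{divisor}

We proceed to a weighted form of the divisor problem, from which both
theorems will follow. Consider a bounded function on $\N^2$ of the shape
$$
\theta(u,v)=\prod_p\theta_p(\nu_p(u),\nu_p(v)),
$$
where $\theta_p\geq0$, $\theta_p(0,0)>0$ and
$\sum_p|\theta_p(0,0)-1|<\infty$. Define $h$ by
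$\theta(u,v)=\sum_{k\mid u}\sum_{l\mid v}h(k,l)$. We say that $\theta$ is
\emph{admissible} if $h(k,l)\ll(kl)^{-1/2}$. In this case the series
$$
\fS(\theta)=\sum_{k,l\in\N}h(k,l)\kappa(kl)
$$
converges absolutely, and it factors over the primes. For
$a,b,\nu\geq0$, the number of pairs $(i,j)$ with $i+j=\nu$, $i\geq a$
and $j\geq b$ equals the number of $k$ with $a+b\leq k\leq\nu$. Hence
\eqref{kappa} gives
\begin{equation}\label{euler}
\fS(\theta)=\prod_p\Big(1-\frac1p\Big)\int_{\cZ_p}
\sum_{i+j=\nu_p(F(\x))}\theta_p(i,j)\dd\x.
\end{equation}

\begin{lem}\label{equi}
Assume {\rm(ERH)}. Let $\theta$ be admissible, and let
$\Phi:\R^3\times\R\to\R$ be bounded, compactly supported and continuous
almost everywhere. Then, as $X\to\infty$,
$$
\frac1{X^3\log X}\sum_{\x\in\cZ}\ \sum_{uv=|F(\x)|}\theta(u,v)\,
\Phi\Big(\frac{\x}X,\frac{\log u}{\log X}\Big)
\to\fS(\theta)\int_{\R^3}\int_0^4\Phi(\x,t)\dd t\dd\x.
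$$
\end{lem}

\begin{proof}
The left-hand side is the integral of $\Phi$ against a positive measure.
By Lemma \ref{upper}, the mass that this measure gives to
$[-M,M]^3\times\R$ is bounded for each fixed $M$. By the usual
approximation argument for weak convergence, it suffices to take
$\Phi(\x,t)=w(\x)\psi(t)$, with $w$ and $\psi$ smooth and compactly
supported.

Lemma \ref{window} allows us to cut off $\psi$ near $t=0,2,4$, at an
arbitrarily small cost. For large $X$, any part of $\psi$ that is
supported outside $[0,4]$ contributes nothing. We may therefore suppose
that $\psi$ is supported in $(0,2)$ or in $(2,4)$. By Lemma \ref{upper},
the vectors with $|F(\x)|\leq X^4/\log X$ contribute $o(1)$. For the
other vectors with $w(\x/X)\neq0$ we have
$$
\frac{\log u}{\log X}=4-\frac{\log v}{\log X}+o(1).
$$
Interchanging the arguments of $\theta$ preserves admissibility and does
not alter $\fS(\theta)$. So the second case reduces to the first.

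Suppose then that $\psi$ is supported in $[2\delta,2-2\delta]$, and fix
$W$ with $\int_0^\infty W(t)t^{-1}\dd t=1$. We have
$$
\psi\Big(\frac{\log u}{\log X}\Big)=\int_0^\infty
\psi\Big(\frac{\log Q}{\log X}\Big)W\Big(\frac uQ\Big)
\frac{\mathrm{d}Q}Q+O\Big(\frac1{\log X}\Big),
$$
and the error term contributes $o(1)$. Let
$X^{2\delta}\leq Q\leq X^{2-2\delta}$. On expanding $\theta$ in terms of
$h$ and putting $q=lu$, we obtain
$$
\sum_{\x\in\cZ}w\Big(\frac{\x}X\Big)\sum_{uv=|F(\x)|}\theta(u,v)
W\Big(\frac uQ\Big)=\sum_{k,l}h(k,l)A_{kl}(X,lQ).
$$
Each $\x$ gives rise to $O(X^\ve)$ triples $(u,k,l)$, so the terms with
$kl>X^{\delta/40}$ contribute $O(X^{3-\delta/80+\ve})$. To the others we
apply Lemma \ref{level}, and we then complete the series over $k$ and
$l$. The result is
$$
\fS(\theta)X^3\int_{\R^3}w(\x)\dd\x+O(X^{3-\delta/100}).
$$
The lemma follows on integrating over $Q$.
\end{proof}

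To prove Theorem \ref{t1} we sort the vectors in $D(X)$ by their
greatest common divisor $k$, so that
$$
D(X)=\sum_{k\leq X}D_k(X),\qquad
D_k(X)=\sum_{\x\in\cZ,\ |\x|\leq X/k}\tau(k^4|F(\x)|).
$$
Put $\theta^{(k)}_p(i,j)=1+4\nu_p(k)$ if $j=0$, and
$\theta^{(k)}_p(i,j)=1$ otherwise. Then
$\sum_{uv=n}\theta^{(k)}(u,v)=\tau(k^4n)$. The function $\theta^{(k)}$
is admissible, because the corresponding $h$ has finite support. Taking
$\Phi$ to be the characteristic function of $[-1,1]^3\times[-1,5]$ in
Lemma \ref{equi}, we find that
$$
\frac{D_k(X)}{X^3\log X}\to\frac{32\,\fS(\theta^{(k)})}{k^3}
$$
for each fixed $k$. By Lemma \ref{upper} the left-hand side is
$O(\tau(k^4)/k^3)$, uniformly in $k$, so we may sum over $k$ by
dominated convergence. Finally \eqref{euler} yields
\begin{align*}
\sum_{k\geq1}\frac{\fS(\theta^{(k)})}{k^3}
&=\prod_p\Big(1-\frac1p\Big)\sum_{e\geq0}\frac1{p^{3e}}
\int_{\cZ_p}\big(1+4e+\nu_p(F(\x))\big)\dd\x\\
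&=\prod_p\Big(1-\frac1p\Big)\int_{\Z_p^3}\big(1+\nu_p(F(\x))\big)\dd\x
=\prod_p\Big(1-\frac1p\Big)\sum_{k\geq0}\frac{\vr(p^k)}{p^{3k}}.
\end{align*}
Each factor is positive, and is $1+O(p^{-3/2})$ by \eqref{g}. Theorem
\ref{t1} follows.

\section{Deduction of Theorem \ref{t2}}

The blow-up identifies $U$ with the subset of $P$ on which
$ryF(\x)\neq0$. A point of $U(\Q)$ is therefore represented in exactly
two ways by a triple $(\x;y,r)$, with $\x\in\cZ$ and coprime integers
$y\neq0$ and $r>0$. The two representations differ in the sign of $\x$.
The height does not depend on the sign of $y$, so $N_{U,H}(B)$ is the
number of such triples with $y>0$ and height at most $B$.

Put $u=\gcd(y,F(\x))$, $s=y/u$ and $v=|F(\x)|/u$. For given $\x$, this
is a bijection from the pairs $(y,r)$ onto the set of
$(u,v,r,s)\in\N^4$ with $uv=|F(\x)|$ and
\begin{equation}\label{coprime}
\gcd(r,su)=\gcd(s,v)=1.
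\end{equation}
Under these conditions the monomials \eqref{sections} have no common
prime factor, and the height is $|\x|\max\{|\x|^2rs,s^2u,r^2v\}$. Hence
$$
N_{U,H}(B)=\sum_{\substack{\x\in\cZ\\ |\x|^3\leq B}}\
\sum_{uv=|F(\x)|}M(\x,u),
$$
where $M(\x,u)$ counts the integer points satisfying \eqref{coprime} in
the region
$$
0<r\leq R=\Big(\frac B{|\x|v}\Big)^{1/2},\qquad
0<s\leq S=\Big(\frac B{|\x|u}\Big)^{1/2},\qquad
rs\leq\frac B{|\x|^3}.
$$
Since $RS=B|\x|^{-3}f(\x)^{-1/2}$, the area of this region is
$$
\cA(\x)=B|\x|^{-3}\phi(f(\x)),
$$
which does not depend on $u$.

The region is closed under decreasing either coordinate. It follows that
$M(\x,u)\leq\cA(\x)$, and also that the region contains
$\cA(\x)/(d_1d_2)+O(R/d_1+S/d_2)$ integer points with $d_1\mid r$ and
$d_2\mid s$. Clearly $M(\x,u)=0$ unless $R,S\geq1$. When $R,S\geq1$ we
detect the conditions $\gcd(r,s)=\gcd(r,u)=\gcd(s,v)=1$ by M\"obius
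inversion, with variables $k\leq\min\{R,S\}$, $k_1\mid u$ and
$k_2\mid v$. Thus $d_i$ is the least common multiple of $k$ and $k_i$.
Completing the sum over $k$, and noting that $\cA(\x)\leq RS$, we obtain
\begin{equation}\label{fibre}
M(\x,u)=\vartheta(u,v)\cA(\x)+O(B^\ve(R+S)).
\end{equation}
Here $\vartheta(u,v)=\prod_p\vartheta_p(\nu_p(u),\nu_p(v))$, with
$$
\vartheta_p(i,j)=\begin{cases}1-1/p^2&\text{if }i=j=0,\\
(1-1/p)^2&\text{if }i,j\geq1,\\ 1-1/p&\text{otherwise.}\end{cases}
$$
The function $h$ attached to $\vartheta$ is
$h(k,l)=\zeta(2)^{-1}\mu(kl)\prod_{p\mid kl}(p+1)^{-1}$, so $\vartheta$
is admissible. Moreover
$$
\sum_{i+j=\nu}\vartheta_p(i,j)=\Big(1-\frac1p\Big)
\Big(1+\frac1p+\Big(1-\frac1p\Big)\nu\Big)
$$
for every $\nu\geq0$. A comparison of \eqref{euler} with Lemma
\ref{densities} now shows that
\begin{equation}\label{series}
\fS(\vartheta)=\prod_p\Big(1-\frac1p\Big)^3\omega_p.
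\end{equation}

Let $N_j$ be the contribution to $N_{U,H}(B)$ from the vectors with
$X/e<|\x|\leq X$, where $X=e^j$. Then $N_0\ll B$. For $j\geq1$ and
$0<\lambda\ll1$, we claim that
\begin{equation}\label{shell}
\sum_{\substack{\x\in\cZ,\ X/e<|\x|\leq X\\ f(\x)\leq\lambda}}
\tau(|F(\x)|)\cA(\x)\ll(\lambda^{1/5}+X^{-1/5})B\log X.
\end{equation}
Indeed, by Lemma \ref{upper}, a range $t/2<f(\x)\leq t$ with
$1/X\leq t\leq\lambda$ contributes $O(t^{1/4}\phi(t)B\log X)$. The range
$f(\x)\leq1/X$ contributes $O(X^{-1/4}B(\log X)^2)$, because
$f(\x)\geq X^{-4}$. Dyadic summation gives the claim. Since $f$ is
bounded, we deduce in particular that $N_j\ll Bj$.

Now fix $a\in(0,1/3)$ and take $j=\lceil a\log B\rceil$, so that
$X=B^{a+o(1)}$. Fix small numbers $\lambda,\delta>0$. Consider a vector
counted in $N_j$ with $f(\x)>\lambda$, and write $u=X^t$. Then
$\cA(\x)\asymp_\lambda RS\asymp_\lambda B/X^3$, and
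$$
R^2=X^{t-t_-+o(1)},\qquad S^2=X^{t_+-t+o(1)},
$$
where $t_-=(5a-1)/a$ and $t_+=(1-a)/a$. For large $B$ there are three
cases. If $t$ lies outside $[t_--\delta,t_++\delta]$, then $M(\x,u)=0$.
If $t$ is within $\delta$ of $t_-$ or $t_+$, we use
$M(\x,u)\leq\cA(\x)$. Lemma \ref{equi} with $\theta=1$ shows that these
terms contribute $O_\lambda(\delta B\log X)$. For the remaining $t$ we
have $R,S\geq X^{\delta/3}$, and \eqref{fibre} becomes
$$
M(\x,u)=(\vartheta(u,v)+o(1))\cA(\x).
$$
The error term here contributes $o(B\log X)$, by \eqref{shell}.

To sum the main term we apply Lemma \ref{equi} with $\theta=\vartheta$.
We take $\Phi(\x,t)=|\x|^{-3}\phi(f(\x))$ on the set where
$$
1/e<|\x|\leq1,\qquad f(\x)>\lambda,\qquad t_-+\delta<t<t_+-\delta,
$$
and $\Phi=0$ elsewhere. Since $f$ is invariant under scaling, we have
$$
\int_{1/e<|\x|\leq1}\frac{\phi(f(\x))}{|\x|^3}\dd\x
=3\int_{|\x|\leq1}\phi(f(\x))\dd\x=\frac{\omega_\infty}2.
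$$
We let $B\to\infty$, then $\delta\to0$, and lastly $\lambda\to0$, using
\eqref{shell} for the vectors with $f(\x)\leq\lambda$. This gives
$$
\lim_{B\to\infty}\frac{N_{\lceil a\log B\rceil}}{B\log B}
=\frac{\omega_\infty}2\,\fS(\vartheta)\,
a\meas\big([0,4]\cap[t_-,t_+]\big)
=\frac{\omega_\infty}2\,\fS(\vartheta)\meas\{b:(a,b)\in\cP\},
$$
with $\cP$ as in \eqref{polygon}. For $a>1/3$ the limit is $0$.

For large $B$ we have
$$
\frac{N_{U,H}(B)-N_0}{B(\log B)^2}
=\int_0^1\frac{N_{\lceil a\log B\rceil}}{B\log B}\dd a,
$$
and the integrand is uniformly bounded because $N_j\ll Bj$. By dominated
convergence,
$$
\lim_{B\to\infty}\frac{N_{U,H}(B)}{B(\log B)^2}
=\frac{\omega_\infty}2\,\fS(\vartheta)\meas(\cP)
=\frac{\omega_\infty}{15}\,\fS(\vartheta).
$$
Together with \eqref{series}, this proves Theorem \ref{t2}.

\begin{thebibliography}{99}

\bibitem{bt} V.V. Batyrev and Y. Tschinkel, Manin's conjecture for toric
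varieties. \emph{J. Algebraic Geom.} {\bf 7} (1998), 15--53.

\bibitem{blomer} V. Blomer, Higher order divisor problems.
\emph{Math. Z.} {\bf 290} (2018), 937--952.

\bibitem{bbdg} V. Blomer, J. Br\"udern, U. Derenthal and G. Gagliardi,
The Manin--Peyre conjecture for smooth spherical Fano threefolds.
arXiv:2203.14841.

\bibitem{bbh} D. Bonolis, T.D. Browning and Z. Huang, Density of
rational points on some quadric bundle threefolds. arXiv:2204.09322.

\bibitem{bb} R. de la Bret\`eche and T.D. Browning, Le probl\`eme des
diviseurs pour des formes binaires de degr\'e 4.
\emph{J. reine angew. Math.} {\bf 646} (2010), 1--44.

\bibitem{clt} A. Chambert-Loir and Y. Tschinkel, On the distribution of
points of bounded height on equivariant compactifications of vector
groups. \emph{Invent. Math.} {\bf 148} (2002), 421--452.

\bibitem{ckps} S. Chan, P. Koymans, C. Pagano and E. Sofos, $6$-torsion
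and integral points on quartic threefolds. arXiv:2403.13359.

\bibitem{daniel} S. Daniel, On the divisor-sum problem for binary forms.
\emph{J. reine angew. Math.} {\bf 507} (1999), 107--129.

\bibitem{e45} P. Erd\H{o}s, On a lemma of Littlewood and Offord.
\emph{Bull. Amer. Math. Soc.} {\bf 51} (1945), 898--902.

\bibitem{e52} P. Erd\H{o}s, On the sum $\sum_{k=1}^xd(f(k))$.
\emph{J. London Math. Soc.} {\bf 27} (1952), 7--15.

\bibitem{f83} G. Faltings, Endlichkeitss\"atze f\"ur abelsche
Variet\"aten \"uber Zahlk\"orpern. \emph{Invent. Math.} {\bf 73}
(1983), 349--366.

\bibitem{f94} G. Faltings, The general case of S. Lang's conjecture.
\emph{Barsotti Symposium in Algebraic Geometry (Abano Terme, 1991)},
175--182, Academic Press, 1994.

\bibitem{fmt} J. Franke, Y.I. Manin and Y. Tschinkel, Rational points of
bounded height on Fano varieties. \emph{Invent. Math.} {\bf 95} (1989),
421--435.

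\bibitem{greaves} G. Greaves, On the divisor-sum problem for binary
cubic forms. \emph{Acta Arith.} {\bf 17} (1970), 1--28.

\bibitem{hb} D.R. Heath-Brown, The circle method and diagonal cubic
forms. \emph{Phil. Trans. R. Soc. Lond. A} {\bf 356} (1998), 673--699.

\bibitem{hoo63} C. Hooley, On the number of divisors of quadratic
polynomials. \emph{Acta Math.} {\bf 110} (1963), 97--114.

\bibitem{hoo86} C. Hooley, On Waring's problem. \emph{Acta Math.}
{\bf 157} (1986), 49--97.

\bibitem{ik} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}.
Amer. Math. Soc. Colloq. Publ. {\bf 53}, 2004.

\bibitem{lp} W.H. Leung and M. Pandey, The divisor function along sums
of two biquadrates. arXiv:2601.11392.

\bibitem{liu} B. Liu, An alternative proof of the extended Riemann
hypothesis for Dedekind zeta functions. arXiv:2612.21460.

\bibitem{manin} Y.I. Manin, Notes on the arithmetic of Fano threefolds.
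\emph{Compositio Math.} {\bf 85} (1993), 37--55.

\bibitem{mm} S. Mori and S. Mukai, Classification of Fano $3$-folds with
$B_2\geq2$. \emph{Manuscripta Math.} {\bf 36} (1981/82), 147--162.

\bibitem{peyre} E. Peyre, Hauteurs et mesures de Tamagawa sur les
vari\'et\'es de Fano. \emph{Duke Math. J.} {\bf 79} (1995), 101--218.

\bibitem{tan} S. Tanimoto, On upper bounds of Manin type.
\emph{Algebra Number Theory} {\bf 14} (2020), 731--761.

\end{thebibliography}
\end{document}
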